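\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem*{Question*}{Question}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\T{\mathbb{T}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\def\e{\varepsilon}\def\be{\mathbf{e}}

\begin{document}
\title[Completeness of center stable foliations]{Completeness of center stable foliations: the sharp growth condition and a robustly transitive counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the center stable and center unstable foliations of a dynamically coherent partially hyperbolic diffeomorphism are complete when the two series $\sum_n\|Df^{\pm n}|_{E^c}\|^{-1}$ diverge, and that this growth condition is optimal. Completeness also holds in a $C^1$ neighborhood of every diffeomorphism with neutral center, in any dimension.

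Dynamical coherence alone does not imply completeness, even for transitive systems. On a closed 3-manifold, we build a $C^1$ open set of transitive, dynamically coherent, partially hyperbolic diffeomorphisms for which neither foliation is complete.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Our setting}
A $C^1$ diffeomorphism $f$ of a closed connected manifold $M$ is \emph{partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. These two bundles are tangent to foliations $\cF^{ss}$ and $\cF^{uu}$. One calls $f$ \emph{dynamically coherent} if $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations $\cF^{cs}$ and $\cF^{cu}$. Their intersection is the center foliation $\cF^c$. Following Bonatti and Wilkinson \cite{BW}, $\cF^{cs}$ is \emph{complete} if
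$$\cF^{cs}(\gamma)=\cF^{ss}(\gamma):=\bigcup_{x\in\gamma}\cF^{ss}(x)\quad\text{for every center leaf }\gamma.$$
Completeness of $\cF^{cu}$ is defined symmetrically.

For $n\in\Z$, put $\Gamma_n=\max_x\|Df^n|_{E^c(x)}\|$. The center is \emph{neutral} if $(\Gamma_n)$ is bounded. Zhang \cite{Z} proved that, in dimension three, a neutral center makes both foliations complete, with leaves that are planes, cylinders or M\"obius bands. Completeness was later obtained under two weaker hypotheses:
\begin{itemize}
\item the center is \emph{topologically neutral}: all iterates of a sufficiently short center path are uniformly short \cite{BZ2};
\item the center is one-dimensional and \emph{quasi-isometric}: for some $K$, the inequality $d_c(x,y)\le1$ implies $d_c(f^nx,f^ny)\le K$ for all $n\in\Z$ (\cite[Proposition 3.7]{M}, see also \cite{F}).
\end{itemize}
Here $d_c$, and later $d_{cs}$, denote distances along leaves.

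Incomplete surfaces $\cF^{ss}(\gamma)$ occur in the incoherent examples of \cite{BGHP}. Whether dynamical coherence implies completeness is recorded as open in \cite[\S1.2]{Z} and \cite[\S2.2]{BZ2}. Zhang also asked whether completeness survives perturbation of a diffeomorphism with neutral center \cite[Questions 1 and 3]{Z}. We settle both problems.

\subsection{Statement of the results}
The first result allows growth such as $\Gamma_{\pm n}=O(n\log n)$.

\begin{mainthm}\label{A}
Let $f$ be a partially hyperbolic diffeomorphism of $M$ with
$$\sum_{n\ge1}\frac1{\Gamma_n}=\sum_{n\ge1}\frac1{\Gamma_{-n}}=\infty.$$
\begin{itemize}
\item[--] If $f$ is dynamically coherent, then $\cF^{cs}$ and $\cF^{cu}$ are complete.
\item[--] If $\dim M=3$, then $f$ is dynamically coherent, and each leaf of $\cF^{cs}$ or $\cF^{cu}$ is a plane, a cylinder or a M\"obius band.
\end{itemize}
\end{mainthm}

The second answers Zhang's questions on robustness, in every dimension.

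\begin{mainthm}\label{B}
Let $f$ be partially hyperbolic with topologically neutral center or, more generally, dynamically coherent with a plaque expansive and quasi-isometric center foliation. Then every $g$ which is $C^1$ close to $f$ is dynamically coherent, and $\cF^{cs}_g$ and $\cF^{cu}_g$ are complete.
\end{mainthm}

The growth condition of Theorem~\ref{A} is exactly the right one.

\begin{mainthm}\label{C}
Let $(a_n)_{n\ge1}$ be any positive non-decreasing sequence with $\sum1/a_n<\infty$. There is a dynamically coherent partially hyperbolic $C^1$ diffeomorphism of a closed 3-manifold with $\Gamma_{\pm n}=O(a_n)$ for which neither $\cF^{cs}$ nor $\cF^{cu}$ is complete. It is leaf conjugate to a diffeomorphism with neutral center.
\end{mainthm}

In particular, completeness is not an invariant of leaf conjugacy. These examples are not transitive, while the notion was introduced for the study of transitive systems. Our main result shows that transitivity does not restore completeness.

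\begin{mainthm}\label{D}
There are a closed 3-manifold $M$ and a non-empty $C^1$ open set of diffeomorphisms of $M$ which are partially hyperbolic, dynamically coherent and transitive, and for which neither $\cF^{cs}$ nor $\cF^{cu}$ is complete.
\end{mainthm}

The classification conjecture of Rodriguez Hertz, Rodriguez Hertz and Ures (see \cite[Conjecture 1]{Z}) was disproved in \cite{BPP} by a non-transitive example. The coherence of the transitive examples of \cite{BGP} was left open there. Our construction gives transitive counterexamples.

\begin{corollary}\label{cor}
For the diffeomorphisms built in Theorem~\ref{D}, no finite lift of an iterate is leaf conjugate to a linear Anosov map of $\T^3$, to a skew product, or to the time one map of an Anosov flow.
\end{corollary}

\begin{Remark}
For neutral center, \cite{Z} also shows that the non-planar leaves are those containing a compact center leaf. We do not extend this to the setting of Theorem~\ref{A}. In Theorem~\ref{D}, the preprint \cite{CP} is used only to pass from generic transitivity to transitivity on an open set.
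\end{Remark}

\begin{Question*}
Can completeness fail for a dynamically coherent, volume preserving, partially hyperbolic diffeomorphism of a 3-manifold?
\end{Question*}

\section{Preliminary}
\subsection{Dynamical coherence, plaque expansiveness and completeness}
A \emph{center $\e$-pseudo orbit} is a sequence $(x_n)_{n\in\Z}$ with $d_c(f(x_n),x_{n+1})<\e$. The center foliation is \emph{plaque expansive} if, for small $\e$, any two such sequences which stay $\e$-close lie in the same local center plaques. A topologically neutral center is quasi-isometric, and it implies dynamical coherence and plaque expansiveness \cite[Theorem 7.5 and Corollary 7.6]{HHU1}.

\begin{theorem}[{\cite[Theorem 7.1]{HPS}, \cite{PSW}}]\label{hps}
Let $f$ be dynamically coherent with plaque expansive center foliation. Every $g$ which is $C^1$ close to $f$ is dynamically coherent, and there is a homeomorphism $h$ sending $\cF^i_g$ to $\cF^i_f$ for $i=c,cs,cu$. As $g\to f$, one has $h\to\mathrm{Id}$ and $\sup_xd_c(hgh^{-1}(x),f(x))\to0$.
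\end{theorem}

In dimension three, a \emph{cs-surface} is a $C^1$ immersed surface tangent to $E^{cs}$. By \cite[Theorem 4.1]{BI}, applied in a finite cover, every point lies on a metrically complete cs-surface. In a small box, every point therefore lies on a cs-surface which is a graph over a fixed disc.

We call $E^{cs}$ \emph{uniquely integrable} if any two cs-surfaces through a point coincide near it. These graphs are then the plaques of an invariant foliation, and each connected cs-surface lies in one leaf.

All our counterexamples use the following obstruction, and its analogue for $\cF^{cu}$.

\begin{lemma}\label{obs}
Let $\alpha$ be a compact invariant center leaf. If $\cF^{cs}(\alpha)$ contains a fixed point $p\notin\alpha$, then $\cF^{cs}$ is not complete.
\end{lemma}
\begin{proof}
Forward orbits in $\cF^{ss}(\alpha)$ converge to $\alpha$, so $p\notin\cF^{ss}(\alpha)$.
\end{proof}

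\subsection{A criterion for partial hyperbolicity}
Let $\dim M=3$, and write $s_1\ge s_2\ge s_3$ for singular values.

\begin{theorem}[\cite{BG}]\label{bg}
Suppose that $(s_2/s_1)(Df^n)$ and $1/s_1(Df^n)$ tend to zero exponentially, uniformly on $M$. Then $f$ has a dominated splitting $E^{cs}\oplus E^u$, with $E^u$ one-dimensional and uniformly expanded.
\end{theorem}
Vectors of $E^{cs}$ then grow at most like $s_2(Df^n)$, and all other vectors grow like $s_1(Df^n)$. If $f^{-1}$ satisfies the same hypotheses, then $f$ is partially hyperbolic, with $E^c=E^{cs}\cap E^{cu}$.

\begin{lemma}\label{lin}
Let $K\subset M$ be compact. Let $\hat E$ be a continuous plane field on $K$, invariant along orbit segments contained in $K$. Assume that there are a compact invariant set $\Lambda\subset K$ and $\tau>0$ such that:
\begin{itemize}
\item for each neighborhood of $\Lambda$, orbit segments in $K$ have a bounded number of points outside it;
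\item on $\Lambda$, for some metric, $\|Df|_{\hat E}\|<e^\tau$ and $Df$ expands $TM/\hat E$ by more than $e^{3\tau}$.
\end{itemize}
Given $\beta>0$, there is $C$ with the following property. Suppose that $z,\dots,f^nz\in K$, that $A=Df^n(z)$, and that $v\in T_zM$ makes an angle at least $\beta$ with $\hat E$. Then $Av$ makes an angle at least $1/C$ with $\hat E$, one has $\|A|_{\hat E}\|\le Ce^{\tau n}$, and
\begin{equation}\label{good}
s_2(A)\le Ce^{\tau n},\qquad s_1(A)\le C\frac{|Av|}{|v|},\qquad\frac{|Av|}{|v|}\ge C^{-1}e^{3\tau n}.
\end{equation}
\end{lemma}
\begin{proof}
Let $J_n$ be the expansion of $TM/\hat E$ by $Df^n$. On all segments in $K$, the hypotheses give $\|Df^n|_{\hat E}\|\le Ce^{\tau n}$ and $J_n\ge C^{-1}e^{3\tau n}$. In the splitting $\hat E\oplus\hat E^\perp$ the derivative is block triangular. The off-diagonal block of $A$ has norm at most
$$C'\sum_{j<n}e^{\tau(n-j)}J_j(z)\le C''J_n(z)\sum_{j<n}e^{-2\tau(n-j)}.$$
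Thus $s_1(A)=O(J_n(z))$. The conclusions follow from $\operatorname{dist}(Av,\hat E)=J_n(z)\operatorname{dist}(v,\hat E)$ and $s_2(A)\le\|A|_{\hat E}\|$.
\end{proof}
When $K=M$, Theorem~\ref{bg} applies and $E^{cs}=\hat E$.

\subsection{Cycles and transitivity}
A \emph{trapping region} of $g$ is an open set $U\ne\emptyset,M$ with $g(\overline U)\subset U$.

\begin{theorem}[{\cite[Theorem 1]{BDK}}]\label{bdk}
Let $q_1,q_2$ be saddles whose stable dimensions differ by one. Assume that the unstable manifold of each meets the stable manifold of the other, and that $q_1$ has a transverse homoclinic point. After an arbitrarily $C^1$ small perturbation, $q_1$ and $q_2$ belong to transitive hyperbolic sets joined by a robust cycle. In particular, they lie robustly in one chain recurrence class.
\end{theorem}

\begin{theorem}\label{cp}
Let $\cV$ be a $C^1$ open set of partially hyperbolic diffeomorphisms with one-dimensional center and no trapping region. The transitive elements contain a residual subset of $\cV$ \cite{BC}, and even an open and dense one \cite[Theorem A]{CP}.
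\end{theorem}

\section{Slow growth along the center: Proof of Theorems~\ref{A} and \ref{B}}
For a center leaf $\gamma$ of a dynamically coherent $f$, and $\e>0$, set
$$U_n=\{z\in\cF^{cs}(\gamma):d_{cs}(f^nz,f^n\gamma)<\e\}.$$
Each point of $\cF^{ss}(\gamma)$ belongs to $U_n$ for all large $n$.

\begin{lemma}\label{step}
Given $K>0$, there are $\e>0$ and $N\ge1$, independent of $\gamma$, such that for all $n$ and all $z\in U_n$:
\begin{enumerate}
\item $f^nz$ is joined to $f^n\gamma$ by a strong stable path of length at most $1$;
\item if $d_c(f^nz,f^nz')\le K$, then $z'\in U_{n+N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By transversality inside the leaves of $\cF^{cs}$, there is $\delta>0$ such that a point at $d_{cs}$-distance less than $\delta$ from a center leaf is joined to it by a strong stable path of length at most $1$. Center holonomy along paths of length at most $K$ is uniformly continuous. Hence, for small $\e\le\delta$, the hypothesis of (2) gives $d_{cs}(f^nz',f^n\gamma)<\delta$. Choose $N$ with $\|Df^N|_{E^s}\|<\e$.
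\end{proof}

The argument of \cite{Z} uses one step of this kind. We add up infinitely many, as in Osgood's uniqueness criterion. The same series governs the growth of interval diffeomorphisms \cite{PoS}.

\begin{proof}[Proof of Theorem~\ref{A}]
By symmetry we only treat $E^{cs}$.

\emph{Completeness.} Apply Lemma~\ref{step} with $K=1$, and let $z\in\cF^{ss}(\gamma)$. Choose $n$ with $z\in U_n$ and $\sum_{j\ge0}1/\Gamma_{n+jN}=\infty$. By induction on $J$, the center ball about $z$ of radius $\sum_{j<J}1/\Gamma_{n+jN}$ lies in $U_{n+JN}\subset\cF^{ss}(\gamma)$. So $\cF^{ss}(\gamma)$ is saturated by center leaves. Any two points of a center stable leaf are joined by finitely many center and strong stable paths. Therefore $\cF^{ss}(\gamma)=\cF^{cs}(\gamma)$.

\emph{Coherence in dimension three.} Let $S$ be a metrically complete cs-surface. Let $\sigma:[0,l]\to M$ be a short unit speed path tangent to $E^{cs}$ and starting on $S$. Consider the continuous family of local strong unstable arcs from $\sigma(s)$ to $S$. Let $u_n(s)$ be the length of the $n$-th iterate of the arc at $\sigma(s)$, so that $u_n(0)=0$.

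The surface $f^n(S)$ is complete, so it contains a disc of uniform size about each of its points. These discs are uniformly transverse to $E^u$. Hence there are $\e,C>0$ such that
$$u_n(s)\le\e\ \text{ and }\ \operatorname{length}(f^n\sigma[s,s'])\le\e\quad\Longrightarrow\quad u_n(s')\le C\e.$$
Fix $N$ with $\|Df^{-N}|_{E^u}\|\le1/C$. By domination, $\|Df^n|_{E^{cs}}\|\le C'\Gamma_n$. Thus, if $u_n\le\e$ on $[0,s]$, then $u_{n-N}\le\e$ on $[0,s+\e/(C'\Gamma_n)]\cap[0,l]$.

Take $m$ in a residue class modulo $N$ along which $\sum1/\Gamma_n$ diverges. Start with $s=0$ and a very large $n$ in this class, and descend to $m$. We get $u_m\le\e$ on $[0,l]$. Since $m$ can be arbitrarily large, $u_0\equiv0$. So $\sigma$ lies in $S$, and $E^{cs}$ is uniquely integrable.

\emph{The leaves.} A leaf $L$ of $\cF^{cs}$ is not compact \cite{HHU2}, so its universal cover $\tilde L$ is a plane. The proof of completeness applies unchanged to the universal covers of the leaves $f^n(L)$. Hence each strong stable leaf of $\tilde L$ meets a given center leaf. It does so only once, by the Poincar\'e--Bendixson theorem. The space of strong stable leaves of $\tilde L$ is thus a line.

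The group $\pi_1(L)$ acts freely on this line, since no strong stable leaf is a circle. By H\"older's theorem it is abelian. A non-compact surface with abelian fundamental group is a plane, a cylinder or a M\"obius band.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $K$ be an integer as in the definition of a quasi-isometric center. Apply Lemma~\ref{step} with the constant $K^2$. Then
\begin{equation}\label{qi}
z\in U_n,\quad d_c(z,z')\le K\quad\Longrightarrow\quad z'\in U_{n+N}.
\end{equation}
As above, this shows that $\cF^{cs}_f$ is complete.

Let $G=hgh^{-1}$, with $h$ given by Theorem~\ref{hps}. For $g$ close to $f$ we have $d_c(G^{2N}z,f^{2N}z)\le1$ for all $z$. Take a center leaf $\gamma$ of $f$ and $x\in\cF^{cs}_f(\gamma)$, and put
$$z_j=f^{-2jN}G^{2jN}(x).$$
The images of $z_j$ and $z_{j+1}$ under $f^{2(j+1)N}$ are at center distance at most $1$, so $d_c(z_j,z_{j+1})\le K$. Since $z_0\in U_m$ for some $m$, \eqref{qi} gives $z_j\in U_{m+jN}$.

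For large $j$, the point $G^{2jN}(x)=f^{2jN}(z_j)$ is therefore joined to $f^{2jN}\gamma=G^{2jN}\gamma$ by a strong stable path of $f$ of length at most $\|Df^{jN-m}|_{E^s}\|$. This length tends to zero.

Apply $h^{-1}$. Along a subsequence, the $g$-iterates of $h^{-1}(x)$ and of $h^{-1}(\gamma)$ become arbitrarily close within plaques of $\cF^{cs}_g$. Hence $h^{-1}(x)\in\cF^{ss}_g(h^{-1}\gamma)$, and $\cF^{cs}_g$ is complete. The same argument applies to the inverses.
\end{proof}

\section{Optimality of the growth condition: Proof of Theorem~\ref{C}}
We first build a diffeomorphism with neutral center by the Dehn twist method of \cite{BPP,BZ1}. The twist is chosen so that one wandering center leaf is invariant and transversely a saddle. We then slow down the motion along that leaf until a fixed point appears.

\subsection{A diffeomorphism with neutral center}
By \cite[Theorem 1.10]{BBY}, every Morse--Smale foliation of $\T^2$ is, up to homeomorphism, the trace of the weak stable foliation on the boundary of an attracting neighborhood of a hyperbolic attractor of a 3-dimensional flow. Apply this to the suspension of a north--south map of the circle. By structural stability the flow $\phi$ can be taken smooth.

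Let $\cA$ be the attractor and $B$ its basin, so that $B\setminus\cA=\T^2\times\R$ and $\phi_s(z,t)=(z,t+s)$. The weak stable foliation is $C^1$, and it equals $\cG\times\R$ on $B\setminus\cA$. Each compact leaf of $\cG$ lies in the weak stable manifold of a periodic orbit, so its holonomy is hyperbolic (see \cite[\S2]{BBY}).

Since $\cG$ has no Reeb component, we can choose smooth coordinates on $\T^2=\R^2/\Z^2$ in which $\cG$ is tangent to a cone $\cC=\{|v_2|\le\kappa|v_1|\}$ and its compact leaves have class $\be=(1,0)$. For $z\in\R^2$, let $\upsilon(z)$ be the height at which the lifted leaf of $z$ meets $\{0\}\times\R$. Then $\upsilon(z+\be)=R(\upsilon(z))$ for a $C^1$ diffeomorphism $R$ of $\R$. It has fixed points $r_\pm$ with $0<R'(r_-)<1<R'(r_+)$.

Fix a shear $Q\in SL(2,\Z)$ with $Q\cC\cap\cC=\{0\}$, and a large $T>0$. Let $(B',\cA')$ be a second copy of $(B,\cA)$. Identify $V=\T^2\times\R$ with $B\setminus\cA$ and with $B'\setminus\cA'$ by
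$$(z,t)\mapsto(z+t\be,Tt)\qquad\text{and}\qquad(z,t)\mapsto(Q^{-1}z+t\be,-Tt)$$
respectively. This gives a closed manifold $M=B\cup B'$. The maps $\phi_T$ on $B$ and $\phi_{-T}$ on $B'$ define a diffeomorphism $f_0$, equal to $(z,t)\mapsto(z,t+1)$ on $V$.

On the universal cover of $V$, the weak stable foliations of $\phi$ in $B$ and in $B'$ have the first integrals
$$\Upsilon=\upsilon(z+t\be),\qquad\Sigma=\upsilon(Q^{-1}z+t\be),$$
and
\begin{equation}\label{saddle}
\Upsilon\circ f_0=R\circ\Upsilon,\qquad\Sigma\circ f_0=R\circ\Sigma.
\end{equation}

\begin{lemma}\label{neutral}
For large $T$, the map $f_0$ is partially hyperbolic with neutral center, and $E^{cs}=\ker d\Upsilon$, $E^{cu}=\ker d\Sigma$ on $V$. The center vector field $X^c$ on $V$ with $dt(X^c)=1$ has norm bounded away from $0$ and $\infty$.
\end{lemma}
\begin{proof}
In $V$, the strong stable direction of $\phi$ on $B$ is spanned by $(u,0)+O(1/T)$, where $u$ is a unit vector in $\cC$. The same holds for $B'$, with $u\in Q\cC$. For large $T$, these two directions are transverse to $\ker d\Sigma$ and to $\ker d\Upsilon$ respectively.

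Under the flow, planes transverse to the strong stable direction converge to the weak unstable bundle of the attractor. The convergence is uniform on a compact fundamental domain of $f_0$ in $V$. Hence $\ker d\Upsilon$ and $\ker d\Sigma$ extend to continuous invariant plane fields on $M$. Apply Lemma~\ref{lin} and Theorem~\ref{bg} to $f_0^{\pm1}$, with $K=M$ and $\Lambda=\cA\cup\cA'$. This gives partial hyperbolicity and identifies the bundles.

The traces of the two plane fields on the tori $\{t=\text{const}\}$ lie in $\cC$ and $Q\cC$. So $E^c$ is transverse to these tori, and $X^c$ is well defined and $Df_0$-invariant.

In $B$, write $X^c$ as a multiple of the generator of $\phi$ plus a strong stable vector. The coefficient of the generator is continuous, non-zero and $f_0$-invariant, so it is bounded away from $0$ and $\infty$. The stable part tends to zero as $t\to+\infty$. The same argument in $B'$ treats $t\to-\infty$. On $\cA\cup\cA'$ the center is the flow direction. Neutrality follows.
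\end{proof}

By the proof of Theorem~\ref{A}, $E^{cs}$ and $E^{cu}$ are uniquely integrable. The center foliation is $C^1$ on $V$. A $C^1$ change of coordinates preserving $t$ therefore gives
$$X^c=\partial_t,\qquad f_0(z,t)=(\eta(z),t+1).$$
The set $\{\Upsilon=r_+,\ \Sigma=r_-\}$ meets each level of $t$ exactly once, because $\cC\cap Q\cC=\{0\}$. It projects to an invariant center leaf $\{z_0\}\times\R$. By \eqref{saddle}, $D\eta(z_0)$ has the eigenvalue $R'(r_-)$ along $\cF^{cs}$ and $R'(r_+)$ along $\cF^{cu}$. The center stable leaf of $\{z_0\}\times\R$ contains a periodic orbit of $\phi$ in $\cA$. Its center unstable leaf contains one in $\cA'$.

\subsection{Slowing down along the center}
\begin{lemma}\label{psi}
There is a $C^1$ diffeomorphism $\psi$ of $\R$ such that:
\begin{itemize}
\item $t\le\psi(t)\le t+1$, and $\psi(t)=t+1$ for large $|t|$;
\item $0$ is the only fixed point, and $\psi'(0)=1$;
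\item every composition of $n$ maps of the form $t\mapsto(1-w)\psi(t)+w(t+1)$, with varying $w\in[0,1]$, has derivative between $1/(Ca_n)$ and $Ca_n$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $c_k=1/a_k-1/a_{k+1}\ge0$, so that $\sum kc_k=\sum1/a_n<\infty$. For $s\ge0$ set
$$\ell(s)=\sum_kc_ke^{-s/k},\qquad u(s)=\delta\int_s^\infty\ell,$$
with $\delta>0$ so small that $u(0)<1$. Then $\ell(n)\ge e^{-1}\sum_{k\ge n}c_k=1/(ea_n)$. The function $\ell$ is log-convex and decays subexponentially, so $\ell(s+1)/\ell(s)$ increases to $1$. Define $\psi$ on $J=[-u(0),u(1)]$ by
$$\psi(-u(s))=-u(s+1),\qquad\psi(0)=0,\qquad\psi(u(s+1))=u(s).$$
Its derivative is $\ell(s+1)/\ell(s)$ at $-u(s)$ and $\ell(s)/\ell(s+1)$ at $u(s+1)$. So $\psi$ is $C^1$ and convex on $J$, with $\psi'(0)=1$. Extend it to $\R$ so that the first two items hold.

Let $t_0,\dots,t_{n-1}$ be the successive images of a point under a composition as in the statement. Then $t_{j+1}\ge\psi(t_j)$, and the $j$-th factor of the derivative lies between $1$ and $\psi'(t_j)$. Only a bounded number of the $t_j\notin J$ give a factor different from $1$.

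Count the $t_j\in[0,u(1)]$ backwards from the last one. The $i$-th is at most $u(i)$, so by convexity their factors have a product between $1$ and $\ell(0)/\ell(n)$. Count the $t_j\in[-u(0),0)$ forwards. The $i$-th is at least $-u(i-1)$, so their factors have a product between $\ell(n)/\ell(0)$ and $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Take a smooth $w:\T^2\to[0,1]$ vanishing only at $z_0$. Let $f=f_0$ outside $V$, and on $V$ set
$$f(z,t)=\big(\eta(z),\ (1-w(z))\psi(t)+w(z)(t+1)\big).$$
This is a $C^1$ diffeomorphism, equal to $f_0$ outside a compact subset of $V$. It acts on center leaves as $f_0$ does, so it preserves $\cF^{cs}$ and $\cF^{cu}$.

On $V$ it strictly increases $t$, except at the fixed point $p=(z_0,0)$. The eigenvalues at $p$ are $R'(r_-)$, $1$ and $R'(r_+)$. Apply Lemma~\ref{lin} and Theorem~\ref{bg} to $f^{\pm1}$, with $\Lambda=\cA\cup\cA'\cup\{p\}$. We find that $f$ is partially hyperbolic, with the same $E^{cs}$ and $E^{cu}$ as $f_0$. It is thus dynamically coherent, and the identity is a leaf conjugacy to $f_0$.

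Lemmas~\ref{neutral} and \ref{psi} give $\Gamma_{\pm n}=O(a_n)$. Both $\cF^{cs}(p)$ and $\cF^{cu}(p)$ contain a periodic orbit of $\phi$, which is a compact invariant center leaf. Lemma~\ref{obs} concludes.
\end{proof}

\section{A transitive example: Proof of Theorem~\ref{D}}
The manifold is obtained by gluing the two ends of a circle bundle, as in \cite{BL}. Dehn twists on such manifolds were used in \cite{BGP}. Here the twisting is very strong, and a fixed point is placed in the gluing region.

\subsection{Construction}
Angles belong to $\R/2\pi\Z$. Let $\omega=4\pi k$, where the integer $k$ will be large.

\emph{The bundle.} On $(\R\cup\{\infty\})^2$, use the coordinates $(\xi,\zeta)$ and their inverses $\bar\xi=1/\xi$, $\bar\zeta=1/\zeta$. Let $P$ be the circle bundle whose fiber coordinates over the charts $(\xi,\zeta)$, $(\bar\xi,\zeta)$, $(\xi,\bar\zeta)$, $(\bar\xi,\bar\zeta)$ are respectively
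$$\theta^-,\qquad\theta^1=\theta^-+\omega\log|\xi|,\qquad\theta^2=\theta^--\omega\log|\zeta|,\qquad\theta^+=\theta^-+\omega\log|\xi/\zeta|.$$
Since $\omega/2\in2\pi\Z$, the map $(\xi,\zeta)\mapsto(e^{1/2}\xi,e\zeta)$ lifts to a diffeomorphism $F$ of $P$ which preserves all four fiber coordinates. Let $\alpha_1$ and $\alpha_2$ be the fibers over the saddles $(\infty,0)$ and $(0,\infty)$.

\emph{The tube.} Let $V=\T^2\times(-9,9)$, with coordinates $(x,y,t)$. Remove from $P$ the parts over the closed discs of radius $e^{-6}$ about $(0,0)$ and $(\infty,\infty)$. Glue $V$ to the rest by
\begin{align*}
(\xi,\zeta)&=e^{t-9}(\cos y,\sin y),&\theta^-&=x&&(3<t<9),\\
(\bar\xi,\bar\zeta)&=e^{-t-9}(\cos x,\sin x),&\theta^+&=y&&(-9<t<-3).
\end{align*}
We obtain a closed manifold $M$. Give it a metric which is Euclidean on $\{|t|\le6\}$.

Put $a(y)=\frac12\sin y\cos y$ and $b(y)=\frac12\cos^2y+\sin^2y$. Choose a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Choose a smooth $m:V\to[0,1]$ which vanishes only at $p=(0,0,0)$, equals $b(y)$ for $t\ge1$, and satisfies $m(y,x,-t)=m(x,y,t)$. Consider the vector field
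$$Y=-\chi(t)a(x)\,\partial_x+\chi(-t)a(y)\,\partial_y+m\,\partial_t.$$
It does not depend on $k$. For $|t|>3$ it is the linear flow $(e^{s/2}\xi,e^s\zeta)$ written in polar coordinates, with $\theta^-$ or $\theta^+$ constant.

So the time one map of $Y$ on $\{-9<t<8\}$ and the map $F$ on $M\setminus\{-4\le t\le3\}$ fit together into a smooth diffeomorphism $f$ of $M$. The formulas
$$(x,y,t)\mapsto(y,x,-t),\qquad(\xi,\zeta,\theta^-)\leftrightarrow(\bar\xi,\bar\zeta,\theta^+)$$
define a smooth involution $\iota$ with $\iota f\iota=f^{-1}$. It fixes $p$, and exchanges $\theta^1$ with $\theta^2$ and $\alpha_1$ with $\alpha_2$.

\emph{Orbits.} Let $D^-=\{-5\le t\le-4\}$ and $D^+=\{4\le t\le5\}$. As $m\le1$, no orbit jumps over these sets. The set
$$N=\{t>-6,\ \sin2y=0\}\cup\{\xi=0\}\cup\{\zeta=0\}\subset M$$
consists of two embedded open annuli $N_1\supset\alpha_1\cup\{p\}$ and $N_2\supset\alpha_2$. We have $f(\overline N)\subset N$, and each forward orbit in $N$ converges to $p$, $\alpha_1$ or $\alpha_2$. Every forward orbit starting outside $\overline N$ eventually crosses the torus $\{t=-6\}$ in the direction of increasing $t$. Hence
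$$L=\bigcup_{n\ge0}f^{-n}(N)$$
is the set of points whose forward orbit crosses that torus finitely many times.

\subsection{Partial hyperbolicity}\label{ph}
\emph{Passages through the tube.} For $t\ge-2$ the coordinate $y$ evolves autonomously. So $\ker dy$ extends from this region to a $Y$-invariant plane field $\hat E$ on $V$. The flow preserves the direction $\partial_y$ in $\{t\le-1\}$, so $\partial_y\notin\hat E$ everywhere. Since $Df(p)=\operatorname{diag}(e^{-1/2},e^{1/2},1)$, Lemma~\ref{lin} applies with $K=\{|t|\le5\}$, $\Lambda=\{p\}$ and $\tau=1/8$.

Fix $\e>0$ so small that the cone field
$$\cC^-=\{|(v_x,v_t)|\le\e|v_y|\}\quad\text{on }D^-$$
meets $\hat E$ only in $0$. For small $\beta>0$, the lemma shows that every passage from $D^-$ to $D^+$ satisfies \eqref{good} on $\cC^-$, and maps $\cC^-$ into
$$\cC^+=\{|v_y|\ge\beta|v|\}\quad\text{on }D^+.$$

Near $D^-$, let $H_0$ be the time elapsed along $Y$ since $\{t=-6\}$. The flow there commutes with translations in $t$, so the level sets of $H_0$ are transverse to $\partial_t$. By compactness, after decreasing $\beta$, there is $C_0$ such that on $D^-$
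\begin{equation}\label{H0}
v\notin\cC^-,\quad|v_x|\le\beta|v|\quad\Longrightarrow\quad|v|\le C_0|dH_0(v)|.
\end{equation}
All constants so far are independent of $k$.

\emph{Passages through the bundle.} Let $(x,y,t)\in D^+$ reach $(x',y',t')\in D^-$ after $n$ iterates of $F$, and let $A$ be the derivative of this passage. Then
$$y'=x+\omega\log|\cot y|,\qquad e^{-t'-9}(\cos x',\sin x')=e^{9-t}\Big(\frac{e^{-n/2}}{\cos y},\frac{e^{-n}}{\sin y}\Big).$$
Put $\rho=1/|\sin y\cos y|$. The second equation gives
\begin{equation}\label{rho}
\rho\ge e^{n/2-11}.
\end{equation}
Differentiating both equations gives
$$A\partial_x=\partial_y,\qquad A\partial_t=\partial_t,\qquad A\partial_y=\pm\omega\rho\,\partial_y+\rho_1\partial_x+\rho_2\partial_t,\quad|\rho_i|\le\rho.$$
Thus $s_2(A)\le1$. For large $k$ we also get $s_1(A)\le2\omega\rho$, $A\cC^+\subset\cC^-$, and $|Av|\ge\beta\omega\rho|v|/2$ on $\cC^+$.

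So both kinds of passage satisfy \eqref{good} on their cones, with a constant $C_1\ge1$ independent of $k$. For passages through the bundle, the last inequality of \eqref{good} holds with an extra factor $\omega$ on the right.

\emph{Partial passages.} The plane field $\ker d\theta^+$ extends continuously to $M\setminus\{|t|<4\}$, as $\ker(\zeta\,d\theta^1-\omega\,d\zeta)$ and $\ker(\xi\,d\theta^2+\omega\,d\xi)$. Lemma~\ref{lin} applies to it, with $\Lambda=\alpha_1\cup\alpha_2$ and $\tau=1/8$. On $D^+$ it is $\ker(\sin y\cos y\,dx-\omega\,dy)$, which meets $\cC^+$ only in $0$ when $\beta\omega>1$.

During any passage, even one which never ends, the iterates of a cone vector therefore stay uniformly transverse to the relevant plane field. By Lemma~\ref{lin} again, every piece of a passage satisfies \eqref{good} on these iterates, with a constant $C_2$ which may depend on $k$.

\begin{proposition}\label{PH}
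For large $k$, the diffeomorphism $f$ is partially hyperbolic. The bundle $E^{cs}$ meets $\cC^\pm$ only in $0$, and $N$ is tangent to $E^{cs}$.
\end{proposition}
\begin{proof}
Let $v\ne0$ be a cone vector or a forward iterate of one, and let $G=|Df^nv|/|v|$. Cut the orbit segment into $r$ full passages and at most two partial ones. The product $s_1s_2$ is submultiplicative, so
$$G\ge C_2^{-2}C_1^{-r}\omega^{(r-1)/2}e^{3\tau n},\qquad(s_1s_2)(Df^n)\le C_2^4C_1^{2r}e^{\tau n}G.$$
Take $\omega\ge C_1^6$. Since $G\le s_1(Df^n)$, we obtain, for a uniform $C$,
\begin{equation}\label{dom}
s_1(Df^n)\ge G\ge C^{-1}e^{3\tau n},\qquad s_2(Df^n)\le Ce^{-2\tau n}G.
\end{equation}
Such a vector $v$ exists at every point outside $\iota(L)$, which is a countable union of surfaces. By continuity, the hypotheses of Theorem~\ref{bg} hold on all of $M$. They hold for $f^{-1}$ by symmetry.

By \eqref{dom}, non-zero cone vectors are not in $E^{cs}$. Finally, $N$ is tangent to the plane fields used above. Its tangent vectors thus grow at most like $e^{\tau n}$, and belong to $E^{cs}$.
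\end{proof}

\subsection{Dynamical coherence}
Cut $M$ along $\{t=-6\}$, and let $\hat M=\bigcup_{j\in\Z}M_j$ be the infinite cyclic cover made of copies of the resulting block. Lift $f$ so that it fixes the lifts of $p$. Then $M_j$ is mapped into $M_j\cup M_{j+1}$.

The \emph{level} of a point of $\hat M$ is the supremum of the $j$ such that its forward orbit meets $M_j$. It is finite exactly over $L$. Each set $\{\text{level}\le j\}$ is closed.

Let $z\notin N$ be an interior point of a block, and let $f^nz$ be a visit to $D^-$ in the next block. Set
$$\Theta(z)=y(f^nz),\qquad H(z)=H_0(f^nz)-n.$$
These functions do not depend on the visit chosen, and they are smooth. By Proposition~\ref{PH} and symmetry, a non-zero center vector on $D^-$ lies in neither $\cC^-$ nor $D\iota(\cC^+)$. So \eqref{H0} gives
\begin{equation}\label{TH}
dH\ne0\quad\text{and}\quad|d\Theta|\le C_0|dH|\quad\text{on }E^c.
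\end{equation}

\begin{lemma}\label{lip}
For large $k$, the form $d\zeta/\zeta$ is bounded on $E^{cs}$ near $\alpha_1$, off $\{\zeta=0\}$. The same holds for $d\xi/\xi$ near $\alpha_2$.
\end{lemma}
\begin{proof}
Take a vector of $E^{cs}$ near $\alpha_1$ and iterate it $n$ times, until it is based in $D^-$. Its image is not in $\cC^-$. Denoting by primes the coordinates of the image, we get $|dy'|\le C(|d\bar\xi'|+|d\bar\zeta'|)$, with $C$ independent of $k$. Now
$$dy'=d\theta^1-\omega\,d\zeta/\zeta,\qquad d\bar\xi'=e^{-n/2}d\bar\xi,\qquad|d\bar\zeta'|=|\bar\zeta'|\,|d\zeta/\zeta|\le|d\zeta/\zeta|.$$
Hence $(\omega-C)|d\zeta/\zeta|\le|d\theta^1|+C|d\bar\xi|$. The proof near $\alpha_2$ is the same.
\end{proof}

\begin{lemma}\label{stay}
For large $k$, a regular path tangent to $E^c$ or to $E^s$ which starts in $N$ stays in $N$ until it reaches $\overline N\setminus N$.
\end{lemma}
\begin{proof}
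For $E^s$, this follows from $E^s\subset TN$ and the unique integrability of $E^s$.

Suppose that a short center path $\sigma$ has $\sigma(0)\in N$ and $\sigma(s)\notin N$ for $s\in(0,1]$. After iterating and shortening it, we may assume that it lies near $\alpha_1$, $\alpha_2$ or $p$. Lemma~\ref{lip} excludes the first two cases.

Let $z=(x,y,t)$ be near $p$, with $y\ne0$. Until its orbit reaches $D^+$, each iterate multiplies $\tan y$ by $e^{1/2}$ and does not increase $|x|$. As $\omega/2\in2\pi\Z$, the function $\Theta$ has a continuous real lift satisfying
\begin{equation}\label{Theta}
\Theta(z)=\omega\log(1/|y|)+O(1).
\end{equation}

The function $m$ is bounded below where $|y|\ge\pi/4$. So $D^+$ is reached after at most $2\log(1/|y|)+O(1)$ iterates. At that moment, the tangent of the second coordinate has modulus between $|y|$ and a constant, so $\rho=O(1/|y|)$. By \eqref{rho}, $D^-$ is reached after at most $2\log(1/|y|)+O(1)$ further iterates. Thus
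$$|H(z)|\le4\log(1/|y|)+O(1).$$
By \eqref{TH}, $H\circ\sigma$ is monotone on $(0,1]$, and therefore
$$|\Theta(\sigma(s))-\Theta(\sigma(1))|\le C_0|H(\sigma(s))-H(\sigma(1))|.$$
Letting $s\to0$ gives $\omega\le4C_0$, which is false for large $k$.
\end{proof}

From now on, $k$ is fixed and large.

\begin{proposition}\label{coh}
The bundles $E^{cs}$ and $E^{cu}$ are uniquely integrable. The level is constant on center stable leaves of $\hat M$, and $L$ is a dense union of center stable leaves.
\end{proposition}
\begin{proof}
A cs-surface is locally swept out by the strong stable arcs through a center arc. By Lemma~\ref{stay}, a cs-surface through a point of $f^{-n}(N)$ coincides with $f^{-n}(N)$ near that point. So each set $\{\text{level}\le j\}$ meets a cs-surface of $\hat M$ in an open and closed subset. The level is therefore constant on connected cs-surfaces.

Suppose that an open set is disjoint from $L$. Some iterate of it contains a segment $I\subset D^-$ parallel to $\partial_y$. For $z\in I$, let $\Theta_j(z)$ be the coordinate $y$ of the orbit of $z$ when it visits $D^-$, $j$ blocks later. This is a smooth function on $I$. By the invariance of the cones and \eqref{dom}, $\min_I|\Theta_j'|\to\infty$. So some $\Theta_j$ takes the value $0$, and $I$ meets $L$. This contradiction shows that $L$ is dense.

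Consider cs-surfaces which are graphs over a small disc. A graph meeting $L$ lies in $L$. By the first paragraph, it is disjoint from every other graph or equal to it. If two graphs differ over some point, then by density a graph contained in $L$ passes strictly between them over that point. It then separates them everywhere. So distinct graphs are disjoint, which is unique integrability. The involution $\iota$ gives the result for $E^{cu}$.
\end{proof}

In particular $p\in N_1\subset\cF^{cs}(\alpha_1)$ and $p\in\cF^{cu}(\alpha_2)$. The circles $\alpha_i\subset N\cap\iota(N)$ are center leaves. By Lemma~\ref{obs}, neither foliation of $f$ is complete.

\subsection{Plaque expansiveness}
\begin{proposition}\label{pe}
The center foliation of $f$ is plaque expansive.
\end{proposition}
\begin{proof}
Let $(x_n)$ and $(x'_n)$ be center $\delta$-pseudo orbits which stay $\delta$-close, with $\delta$ small. By symmetry, it suffices to show that $x_0$ and $x_0'$ lie in the same local center stable plaque. Suppose that they do not.

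Let $I_n$ be the short strong unstable arc from $x_n$ to the local center stable plaque of $x'_n$. The map $f$, followed by local center stable holonomy, is a homeomorphism from $I_n$ to $I_{n+1}$. By Proposition~\ref{coh}, $I_0\cap L$ is infinite. Take $z_0\in I_0\cap L$, and let $z_n\in I_n$ be its successive images. Then $d_{cs}(f(z_n),z_{n+1})=O(\delta)$.

Lift $(z_n)$ to $\hat M$. Its level is finite and constant, and it cannot cross the boundary of a block backwards. So it eventually stays in one block.

In the tube, $t$ increases strictly along orbits other than $p$. In the bundle, $|\xi|$ and $|\zeta|$ do not decrease, and one of them increases strictly off $\alpha_1\cup\alpha_2$. The chain recurrent set in a block is therefore $\{p\}\cup\alpha_1\cup\alpha_2$. For small $\delta$, the sequence $z_n$ eventually stays in a prescribed small neighborhood of one of these three sets.
\begin{itemize}
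\item Near $\alpha_1$, the map $f$ adds $1$ to $\log|\zeta|$, and by Lemma~\ref{lip} each jump changes it by $O(\delta)$. So $\zeta(z_n)=0$. In the same way, $\xi(z_n)=0$ near $\alpha_2$.
\item Near $p$, project $z_n$ to $\cF^{uu}_{loc}(p)$ along center stable plaques. The projections form a true forward orbit which stays near $p$, so they equal $p$. Thus $z_n$ lies in the plaque of $p$.
\end{itemize}
In all cases, $z_n$ lies in a fixed compact subset of $N$ for large $n$. Two different choices of $z_0$ give two different points of $I_n$ in that subset. This is impossible for small $\delta$, since $N$ is embedded and transverse to $E^u$.
\end{proof}

\subsection{Ending the proof of Theorem~\ref{D}}
By Proposition~\ref{pe} and Theorem~\ref{hps}, all $g$ in a small neighborhood $\cU$ of $f$ are dynamically coherent and leaf conjugate to $f$.

\emph{Failure of completeness.} Suppose that $g\in\cU$ has a fixed point $p_g$ close to $p$. The constant sequences $h(p_g)$ and $p$ are nearby center pseudo orbits of $f$. So $h(p_g)\in\cF^c(p)$, and
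$$p_g\in\cF^{cs}_g(h^{-1}\alpha_1)\cap\cF^{cu}_g(h^{-1}\alpha_2).$$
By Lemma~\ref{obs}, neither foliation of $g$ is complete. It remains to find an open set of transitive $g\in\cU$ with such a fixed point. We use a robust cycle, in the spirit of \cite{BD}.

\emph{Trapping regions.} By Proposition~\ref{coh}, every strong unstable leaf of $f$ meets $L$. So an iterate of it crosses $N$ transversely near $p$, $\alpha_1$ or $\alpha_2$. Along this iterate, the real lift of $\Theta$ is unbounded near the crossing. This follows from \eqref{Theta} near $p$, and from $\Theta=\theta^+$ near the $\alpha_i$. Hence $\Theta$ takes the values $\pi$ and $\pi/2$.

Points of $D^-$ with $y=\pi$ converge to $\alpha_1$, and those with $y=\pi/2$ converge to $\alpha_2$. So every strong unstable leaf meets both $W^s(\alpha_1)$ and $W^s(\alpha_2)$. By symmetry, every strong stable leaf meets $W^u(\alpha_1)$.

By compactness and transversality, after shrinking $\cU$, these properties of $\alpha_1$ hold for its continuation $\alpha_g$, for all $g\in\cU$. Suppose that $g$ has a trapping region. The maximal invariant set in this region is compact and saturated by strong unstable leaves, so it meets $\alpha_g$. Likewise, the maximal invariant set in the complement meets $\alpha_g$. Consequently $g$ has no trapping region if $\alpha_g$ lies in a single chain recurrence class.

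\emph{A robust cycle.} Near $\alpha_1$ we have $f(\bar\xi,\zeta,\theta^1)=(e^{-1/2}\bar\xi,e\zeta,\theta^1)$. Fix $q_1\in\alpha_1$. Along a fundamental domain of a branch of $\cF^{uu}_{loc}(q_1)$, the function $\Theta=\theta^1-\omega\log|\zeta|$ makes $2k$ turns. So this branch contains two points $w,w'\in W^s(\alpha_1)$ on distinct orbits. They lie in the strong stable leaves of points $q_2,q_2'\in\alpha_1$. We make three successive perturbations, all arbitrarily small.
\begin{enumerate}
\item Near $w$, push along $W^s(\alpha_1)$ so that $q_2\notin\{q_1,q_2'\}$.
\item Near $p$, away from the orbits of $w$ and $w'$, change the center eigenvalue so that $p$ becomes a hyperbolic fixed point.
\item In a thin neighborhood of $\alpha_1$, add to the coordinate $\theta^1$ of the image a small term $\varphi(\theta^1)$, multiplied by a bump function of $(\bar\xi,\zeta)$. Choose $\varphi$ with exactly two zeros, both simple, so that $q_1$ is attracting and $q_2$ is repelling in $\alpha_1$.
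\end{enumerate}
The orbit of $w$ meets the last neighborhood only where $\varphi=0$. So $w\in W^u(q_1)\cap W^s(q_2)$. The two arcs of $\alpha_1\setminus\{q_1,q_2\}$ lie in $W^u(q_2)\cap W^s(q_1)$. Since $q_2'\ne q_2$, the point $w'$ is homoclinic to $q_1$, and it is transverse by partial hyperbolicity.

Theorem~\ref{bdk} gives a non-empty open set $\cV\subset\cU$, arbitrarily close to this map, on which $q_1$ and $q_2$ lie in one chain recurrence class. For $g\in\cV$ the fixed point near $p$ persists. Moreover, $\alpha_g$ consists of $q_1$, $q_2$ and orbits going from $q_2$ to $q_1$, so it lies in that class. Thus no $g\in\cV$ has a trapping region. By Theorem~\ref{cp}, $\cV$ contains a non-empty open set of transitive diffeomorphisms. This proves Theorem~\ref{D}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
We show that $f$ has a compact center leaf, a non-compact one and a non-periodic one. These properties pass to iterates, finite lifts and leaf conjugates, and they exclude the three models in turn.

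The leaf $\alpha_1$ is compact. Let $N'$ be the component of $N_1\setminus\alpha_1$ containing $p$. Let $\gamma\subset N'$ be the curve given by $x=0$ in $V$ and by $\theta^-=0$ in $P$. Its part in $\{|t|<6\}$ lies in $N\cap\iota(N)$, so by invariance $\gamma$ is a center curve. It spirals to $\alpha_1$, so its leaf is not compact.

By Proposition~\ref{coh}, $\cF^{cs}(p)=\bigcup_{n\ge0}f^{-n}(N_1)$. Inside this leaf, $\bigcup_{n\ge0}f^{-n}(N'\setminus\gamma)$ is a component of the complement of $\alpha_1\cup\cF^c(p)$, so it is saturated by center leaves. It is an increasing union of open discs, hence a plane. It contains a forward invariant component of $\cF^{ss}_{loc}(p)\setminus\{p\}$. By the Poincar\'e--Bendixson theorem, each center leaf meets this arc at most once. The center leaves which meet it are therefore not periodic.
\end{proof}

\end{document}
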